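\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\e}{\epsilon}
\newcommand{\p}{\partial}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\cH}{\mathcal H}
\newcommand{\cR}{\mathcal R}
\newcommand{\bU}{\mathbf U}
\newcommand{\bV}{\mathbf V}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}

\begin{document}

\title[The Euler--Korteweg system with boundary]{Well-posedness and Zero Capillarity Limit for the Euler--Korteweg System with Strong Density Boundary Layer}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Euler--Korteweg system with a general capillarity coefficient is considered in a smooth bounded domain or a half-space of $\mathbb R^d$, under the non-penetration condition for the velocity and a Dirichlet, Neumann or Robin condition for the density. The initial boundary value problem is shown to be locally well-posed in Sobolev spaces, for large data with vorticity. The zero capillarity limit is then justified for prepared data, on the whole time interval of a given smooth Euler flow. The limit follows from the nonlinear stability of approximate solutions whose density has a boundary layer of order one, with no smallness assumption on the flow or on the layer.
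\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with an inviscid capillary fluid confined by a solid wall. The fluid fills a domain $\Omega\subset\mathbb R^d$, $d\ge2$, which is either smooth and bounded or a half-space. Its density $\rho>0$ and velocity $u$ obey the Euler--Korteweg system
\begin{equation}\label{EK}
\left\{
\begin{array}{l}
\p_t\rho+\dv(\rho u)=0,\\[2pt]
\p_tu+u\cdot\nabla u+\nabla\mu_\e(\rho)=0,\\[2pt]
\mu_\e(\rho)=g(\rho)-\e^2\big(K(\rho)\Delta\rho+\frac12K'(\rho)|\nabla\rho|^2\big).
\end{array}\right.
\end{equation}
Here $\e>0$ is the capillary length, and $g$ and $K>0$ are smooth functions on $(0,\infty)$. The pressure is determined by $p'(\rho)=\rho g'(\rho)$ and need not be monotone. A constant $K$ gives the van der Waals--Korteweg theory of a liquid and its vapor, while $K=1/(4\rho)$ gives quantum hydrodynamics.

With $n$ the outer unit normal, we impose on $\p\Omega$ the conditions
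\begin{equation}\label{BC}
u\cdot n=0,\qquad \B\rho=b,
\end{equation}
where $\B$ is one of the two operators
\[
\text{(D)}\quad \B\rho=\rho,\qquad\qquad \text{(R)}\quad \B\rho=\e\p_n\rho+a\rho .
\]
The functions $a,b$ are smooth on $\p\Omega$ and independent of time, and $b>0$ in case (D). Case (R) contains the Neumann condition. For constant $K$ it is the natural condition attached to a quadratic wall energy in the theory of wetting \cite{Cahn,dG}. In the half-space we fix a density $\rho_\infty>0$ at infinity, and assume that $a$ is constant and $b=\B\rho_\infty$ outside a compact set.

We address two questions: whether \eqref{EK}--\eqref{BC} can be solved for fixed $\e$, and how its solutions behave as $\e\to0$. The formal limit is the compressible Euler system
\begin{equation}\label{Euler}
\left\{
\begin{array}{l}
\p_t\rho^0+\dv(\rho^0u^0)=0,\\[2pt]
\p_tu^0+u^0\cdot\nabla u^0+\nabla g(\rho^0)=0,
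\end{array}\right.
\qquad u^0\cdot n|_{\p\Omega}=0 .
\end{equation}
It admits no boundary condition for the density. Except in special cases such as the Neumann one, the density must therefore vary by an amount of order one across a layer of width $\e$.

Both questions are well understood without boundary. Benzoni-Gavage, Danchin and Descombes \cite{BDD} proved local well-posedness in $\mathbb R^d$; see \cite{BMM} for irrotational flows on the torus and \cite{AH} for small global solutions. For the zero capillarity limit we refer to \cite{AV,BC,GT}. Much less is known in the presence of a wall. Audiard \cite{Aud} studied the linearized problem in a half-space. Audiard and Vassenet \cite{AV} obtained nonlinear a priori estimates there, which degenerate as $\e\to0$, and explained the degeneracy by a formal expansion with boundary layers. For no-flux conditions, where the layer is weak, Antonelli and Cacchi\`o \cite{AC} proved by a relative energy argument that finite energy weak solutions converge to strong Euler solutions. To our knowledge, no local existence theorem was available for \eqref{EK}--\eqref{BC} with general $K$ and vorticity, and its boundary layer expansions had not been justified. We prove both results here.

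Our treatment of the layer follows an idea from plasma models. Ju, Luo and Xu \cite{JLX} proved the stability of a strong density layer, coupled to a weak velocity layer, for the Navier--Stokes--Poisson system. They built on the work of G\'erard-Varet, Han-Kwan and Rousset \cite{GHR} on the Euler--Poisson system. In that approach the solution is compared with an approximation of high order, in an energy weighted so that the terms of size $\e^{-1}$ cancel. The layer then enters only through its material derivative, which is bounded because the flow is tangent to the wall. Each further derivative is allowed to cost a power of $\e$, and the derivatives that cannot be commuted with the equations are recovered from the equations and the vorticity.

Two supports of that argument are missing for \eqref{EK}. In \cite{JLX} the viscosity provides solutions for fixed $\e$, as well as a damped equation for the normal derivative of the density. Moreover, the electric potential is two derivatives smoother than the density, whereas $\mu_\e(\rho)$ is two derivatives rougher. System \eqref{EK} is in effect a quasilinear Schr\"odinger equation coupled to a transport equation for which the wall is characteristic. Its first order terms can cause a loss of derivatives, and the operators used in \cite{BDD} to avoid this loss do not preserve \eqref{BC}. The way around these difficulties is described at the end of the next section.

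We finally mention some related work. With viscosity the Korteweg system is parabolic, and strong solutions in bounded domains were constructed by Kotschote \cite{Kot}. For quantum hydrodynamics on an interval, see \cite{NS}. Irrotational flows with $K=1/(4\rho)$ reduce to a semilinear Schr\"odinger equation. Its semiclassical limit was studied by Grenier \cite{Gr} in the whole space, by Lin and Zhang \cite{LZ} and Chiron and Rousset \cite{CR} with the Neumann condition, and by Gui and Zhang \cite{GZ} for small data with a Dirichlet condition on the wave function. The linearized energy of \cite{CR} is a relative of the one used below.

We write $\|\cdot\|$ for the norm of $L^2(\Omega)$, and
\[
\|f\|_{H^k_\e}=\sum_{|\alpha|\le k}\|(\e\nabla)^\alpha f\|.
\]
Constants $C,c>0$ do not depend on $\e\in(0,1]$. We set $(v\wedge w)_{ij}=v_iw_j-v_jw_i$, $\curl w=\nabla\wedge w$ and $(\nabla u)_{ij}=\p_ju_i$. In the half-space, smooth data, sources and solutions are understood to have all their derivatives in $L^2\cap L^\infty$. There the value at infinity is tacitly subtracted from a density, or from a function of it, whenever square integrability is involved.

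\section{Main results}

\subsection{Approximate solutions}
Let $(\rho^0,u^0)$ be a smooth solution of \eqref{Euler} on $[0,T]$ with $\inf\rho^0>0$ and $\inf g'(\rho^0)>0$. Denote by $\varrho(t,y)$ the trace of $\rho^0$ on $\p\Omega$, and put
\[
\Pi(\theta,\varrho)=\int_\varrho^\theta\big(g(\tau)-g(\varrho)\big)d\tau,\qquad
\Phi(\theta,\varrho)=\operatorname{sgn}(\theta-\varrho)\sqrt{2\Pi(\theta,\varrho)/K(\theta)} .
\]
We make the following assumption.

\smallskip
\noindent\textbf{(H)} There is a smooth function $\rho_w>0$ on $[0,T]\times\p\Omega$ such that $\Pi(\theta,\varrho)>0$ for all $\theta\ne\varrho$ in the closed interval with endpoints $\varrho$ and $\rho_w$. In case (D), $\rho_w=b$. In case (R),
\begin{equation}\label{sign}
\Phi(\rho_w,\varrho)+a\rho_w=b,\qquad \inf\big(\p_\theta\Phi(\rho_w,\varrho)+a\big)>0 .
\end{equation}

On that interval, $\Phi$ is the product of $\theta-\varrho$ and a smooth positive function. Hence the solution of
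\begin{equation}\label{profile}
\p_z\Theta=-\Phi(\Theta,\varrho)\quad(z>0),\qquad \Theta|_{z=0}=\rho_w,
\end{equation}
is global, and $\Upsilon^0(t,y,z):=\Theta-\varrho$ decays exponentially in $z$ with all its derivatives.

\begin{rmk}
Assumption (H) always holds in case (D) if $g'>0$, whatever the size of $b-\varrho$. It always holds for the Neumann condition, with $\rho_w=\varrho$. For a van der Waals law it allows layers that cross the region where $g'<0$. The role of the inequality in \eqref{sign} is explained in Remark \ref{sharp}.
\end{rmk}

Let $\delta(x)$ be the distance to $\p\Omega$. In a thin collar of the boundary, let $y(x)$ be the nearest boundary point and $\nu=\nabla\delta$. Let $\chi=\chi(\delta)$ be a cut-off supported in the collar and equal to one near $\p\Omega$. We denote by $\A$ the class of families
\begin{equation}\label{classA}
f=f^o(t,x,\e)+f^b\big(t,x,\delta(x)/\e,\e\big),
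\end{equation}
where $f^o$ and $f^b(t,x,z,\e)$ are smooth up to $\e=0$, and $f^b$ is supported in the collar and decays faster than any power of $z$ with all its derivatives.

\begin{prop}\label{app}
Assume {\rm(H)}. For every integer $N\ge1$ and all small $\e$, there is a smooth pair $(\rho_a,u_a)$ on $[0,T]$, called the approximate solution of order $N$, which satisfies \eqref{BC} and has the following properties.

\noindent\textbf{(i)} $\rho_a-\rho^0-\chi\Upsilon^0(t,y,\delta/\e)\in\e\A$ and $u_a-u^0\in\e\A$.

\noindent\textbf{(ii)} There are $R_\rho,R_u\in\A$, with $R_\rho=0$ on $\p\Omega$, such that
\[
\p_t\rho_a+\dv(\rho_au_a)=\e^NR_\rho,\qquad
\p_tu_a+u_a\cdot\nabla u_a+\nabla\mu_\e(\rho_a)=\e^NR_u .
\]

\noindent\textbf{(iii)} The approximate solutions of orders $N$ and $N'>N$ differ by an element of $\e^N\A$.
\end{prop}

\subsection{Main theorems}
From now on, $s$ is an even integer with $s>\frac d2+4$. Thus $s=6$ is allowed for $d=2,3$. Given initial data $(\rho_0,u_0)$, let $(\rho_j,u_j)$ be the value of $\p_t^j(\rho,u)$ at $t=0$, computed formally from \eqref{EK}. The compatibility conditions are
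\begin{equation}\label{compat}
\B\rho_0=b,\qquad \B\rho_j=0\quad(j\ge1),\qquad u_j\cdot n=0\quad(j\ge0)\qquad\text{on }\p\Omega .
\end{equation}
We assign the order $2j+1$ to the condition on $u_j$. The condition on $\rho_j$ has order $2j$ in case (D) and $2j+1$ in case (R). The conditions of order at most $s$ make sense for data in $H^{s+1}\times H^s$.

Our first result requires no assumption on $g$.

\begin{thm}\label{T1}
Fix $\e>0$. Let $(\rho_0,u_0)\in H^{s+1}\times H^s$ be compatible up to order $s$, with $\rho_0>0$ and
\[
\|\rho_0\|_{H^{s+1}}+\|u_0\|_{H^s}+\|1/\rho_0\|_{L^\infty}\le M_0 .
\]
There is $T_0>0$, depending on the initial data only through $M_0$, such that \eqref{EK}--\eqref{BC} has a unique solution with these data satisfying $\inf\rho>0$ and
\[
\p_t^j(\rho,u)\in L^\infty\big(0,T_0;H^{s+1-2j}\times H^{s-2j}\big),\qquad 0\le j\le s/2 .
\]
On this set of data, the solution map is Lipschitz from $H^1\times L^2$ to $C([0,T_0];H^1\times L^2)$. If the data are smooth and compatible to all orders, the solution is smooth on $[0,T_0]$.
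\end{thm}

The second result is the stability of the approximate solution on $[0,T]$. For a solution $(\rho^\e,u^\e)$ of \eqref{EK}--\eqref{BC}, we write
\[
r=\rho^\e-\rho_a,\qquad w=u^\e-u_a,\qquad \bV=(r,\e\nabla r,w).
\]

\begin{thm}\label{T2}
Assume {\rm(H)} and let $N>1+\frac d2$. There are $\e_0,c_0,C>0$ such that the following holds for $0<\e\le\e_0$. Suppose that the initial data belong to $H^{s+1}\times H^s$, are compatible up to order $s$, and satisfy
\[
\|\bV(0)\|_{H^s_\e}\le c_0\,\e^{1+d/2}.
\]
Then the solution of \eqref{EK}--\eqref{BC} exists on $[0,T]$, and
\begin{equation}\label{main}
\sup_{0\le t\le T}\|\bV(t)\|_{H^s_\e}\le C\big(\|\bV(0)\|_{H^s_\e}+\e^N\big).
\end{equation}
Moreover, there exist smooth data, compatible to all orders, with $\|\bV(0)\|_{H^s_\e}\le C\e^N$.
\end{thm}

By Sobolev's inequality, \eqref{main} gives $|\bV|+|\e\nabla\bV|\le C\e$. In view of Proposition \ref{app}, we obtain, uniformly on $[0,T]$,
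\begin{gather*}
\|\rho^\e-\rho^0-\chi\Upsilon^0(t,y,\delta/\e)\|_{L^2\cap L^\infty}+\|u^\e-u^0\|_{L^2\cap L^\infty}\le C\e,\\
\|\rho^\e-\rho^0\|\le C\e^{1/2},\qquad \|\nabla u^\e\|_{L^\infty}\le C .
\end{gather*}
The rate $\e^{1/2}$ is exact unless $\rho_w\equiv\varrho$. Note that Theorem \ref{T2} concerns prepared data: the formation of the layer from data that do not contain it is not treated.

Let us describe the proofs. The only vector field that we commute with the full system is $\p_t$, counted as two space derivatives. It preserves \eqref{BC}, and its commutators are no stronger than the quantity being estimated. All space derivatives are then recovered from two elliptic estimates and the vorticity. This scheme is classical for hyperbolic boundary problems, see Dafermos and Hrusa \cite{DH} and Schochet \cite{Sch}.

To construct solutions, one also needs an iteration that loses no derivative, and freezing the coefficients in the variables $(\rho,u)$ does not provide one. We freeze them in the variables $(\rho,\rho u)$ instead. The frozen operator then differs from the true linearization only by terms that are bounded in the energy space. The curl of the momentum is not transported, but we show that its top derivatives are, after a correction of lower order.

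For Theorem \ref{T2}, the linearized momentum equation is multiplied by $\rho w$, which produces the counterpart of the cancellation in \cite{JLX}. The potential part of the resulting energy is not pointwise positive. Its coercivity follows from the first order equation \eqref{profile}, by the classical device of completing a square. The threshold $\e^{1+d/2}$ keeps the error Lipschitz, as in the work of Gu\`es \cite{Gu93} on geometric optics.

\section{Proof of the main theorems}

Subsections 3.1 and 3.2 contain the tools common to both theorems. Theorem \ref{T1} is proved in Subsection 3.3, and Proposition \ref{app} in Subsection 3.4. The last two subsections give the estimates that are uniform in $\e$ and the proof of Theorem \ref{T2}.

\subsection{Preliminaries}
Set $Z=\e\p_t$. For $\alpha=(\alpha_0,\alpha')$, let $\p^\alpha=Z^{\alpha_0}(\e\nabla)^{\alpha'}$, and call $\langle\alpha\rangle=2\alpha_0+|\alpha'|$ the weight of $\p^\alpha$. At each time we define
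\[
\|f\|_{\cH^k}=\sum_{\langle\alpha\rangle\le k}\|\p^\alpha f\| .
\]
The Sobolev, trace and interpolation inequalities give, for every $\kappa>0$,
\begin{gather}
\|f\|_{L^\infty}\le C\e^{-d/2}\|f\|_{H^{s-4}_\e},\qquad \e\|f\|^2_{L^2(\p\Omega)}\le C\|f\|^2_{H^1_\e},\label{sob}\\
\|f\|_{\cH^{s-1}}\le\kappa\|f\|_{\cH^s}+C_\kappa\sum_{j<s/2}\|Z^jf\| .\label{interp}
\end{gather}
The last one uses that $s$ is even.

Next, let $k\le s$. Suppose that $\alpha_1$ has the largest weight among $\alpha_1,\dots,\alpha_p$, that $\langle\alpha_1\rangle\le k$, and that $\sum_i\langle\alpha_i\rangle\le k+2$. Then
\begin{equation}\label{prod}
\Big\|\prod_{i=1}^p\p^{\alpha_i}f_i\Big\|\le C\|f_1\|_{\cH^k}\prod_{i=2}^p\big(\e^{-d/2}\|f_i\|_{\cH^{s-2}}\big).
\end{equation}
Indeed, the first factor lies in $H_\e^{k-\langle\alpha_1\rangle}$ and the others lie in $H_\e^{s-2-\langle\alpha_i\rangle}$. All these exponents are nonnegative, and the H\"older and Sobolev inequalities apply because $s-4>d/2$. Only the time derivatives that occur on the left are needed on the right.

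Finally, for $k\ge0$ we have the elliptic estimates
\begin{align}
\|w\|_{H^{k+1}_\e}&\le C\big(\|\e\dv w\|_{H^k_\e}+\|\e\curl w\|_{H^k_\e}+\|w\|\big)&&\text{if }w\cdot n=0,\label{divcurl}\\
\|r\|_{H^{k+3}_\e}&\le C\big(\|\e^3\nabla\Delta r\|_{H^k_\e}+\|r\|_{H^{k+2}_\e}\big)&&\text{if }\B r=0.\label{ell}
\end{align}
They follow from the usual estimates for the div--curl system and for the Dirichlet and Neumann problems \cite{LM,Schw}, after multiplication by powers of $\e$. In case (R) one uses $\e\|\p_nr\|_{H^{k+3/2}(\p\Omega)}\le C\|r\|_{H^{k+2}}$. We shall also use the corresponding regularity statements.

\subsection{Energy estimate for the linearized system}
Let $\rho>0$, $u$ and $q$ be given on $[0,T]\times\Omega$, with $u\cdot n=0$ on the boundary. Put
\[
D_t=\p_t+u\cdot\nabla,\qquad Lr=-\e^2\dv(K(\rho)\nabla r)+qr,
\]
and consider the system
\begin{equation}\label{lin}
\left\{
\begin{array}{l}
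\p_tr+\dv(ru+\rho w)=f,\\[2pt]
D_tw+w\cdot\nabla u+\nabla Lr=F,\\[2pt]
w\cdot n=0,\quad \B r=0\quad\text{on }\p\Omega .
\end{array}\right.
\end{equation}
This is the linearization of \eqref{EK} at $(\rho,u)$ when $q$ equals
\[
q[\rho]:=g'(\rho)-\e^2\big(K'(\rho)\Delta\rho+\tfrac12K''(\rho)|\nabla\rho|^2\big).
\]
Let $\mathcal V=H^1_0(\Omega)$ in case (D) and $\mathcal V=H^1(\Omega)$ in case (R). On $\mathcal V$ define
\[
Q(r,\psi)=\int_\Omega\big(\e^2K(\rho)\nabla r\cdot\nabla\psi+qr\psi\big)+\e\int_{\p\Omega}aK(\rho)r\psi ,
\]
where the boundary term is absent in case (D). Then $\int_\Omega\psi Lr=Q(r,\psi)$ whenever $\B r=0$ and $\psi\in\mathcal V$.

\begin{prop}\label{energy}
Assume that, on $[0,T]$,
\begin{gather}
\|(\rho,1/\rho,q,D_t\rho,D_tq,u,\nabla u,\e\nabla\dv u)\|_{L^\infty}\le M,\label{h1}\\
Q(\psi,\psi)\ge M^{-1}\|\psi\|^2_{H^1_\e}\quad\text{for all }\psi\in\mathcal V.\label{h2}
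\end{gather}
Let $(r,w)\in C([0,T];H^3\times H^2)\cap C^1([0,T];H^1\times L^2)$ solve \eqref{lin}, with $f(t)\in\mathcal V$. Then
\[
\|(r,\e\nabla r,w)(t)\|\le C(M,T)\Big(\|(r,\e\nabla r,w)(0)\|+\int_0^t\big(\|f\|_{H^1_\e}+\|F\|\big)\Big).
\]
\end{prop}

\begin{proof}
Multiply the second equation by $\rho w$. Since $u$ is tangent to the boundary, $D_tr+r\dv u-f$ belongs to $\mathcal V$. Therefore
\[
\int_\Omega\rho w\cdot\nabla Lr=-\int_\Omega\dv(\rho w)\,Lr=Q(r,D_tr+r\dv u-f).
\]
Neither $\nabla\rho$ nor $\nabla q$, both of size $\e^{-1}$ in a strong layer, appears on the right.

We have $D_t\nabla r=\nabla D_tr-(\nabla u)^T\nabla r$. The transport formulas in $\Omega$ and on $\p\Omega$, together with \eqref{sob} and \eqref{h1}, give
\[
\Big|\frac d{dt}Q(r,r)-2Q(r,D_tr)\Big|+|Q(r,r\dv u)|\le C\|r\|^2_{H^1_\e}.
\]
Also, $|Q(r,f)|\le C\|r\|_{H^1_\e}\|f\|_{H^1_\e}$, and
\[
\Big|\frac d{dt}\int_\Omega\rho|w|^2-2\int_\Omega\rho w\cdot D_tw\Big|\le C\|w\|^2 .
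\]
Thus $E=Q(r,r)+\int_\Omega\rho|w|^2$ satisfies $E'\le CE+CE^{1/2}(\|f\|_{H^1_\e}+\|F\|)$, by \eqref{h2}. Gronwall's inequality completes the proof.
\end{proof}

\subsection{Local well-posedness}
We first show that nearly compatible data can be made compatible. By the defect of a condition in \eqref{compat} we mean the difference of its two sides.

\begin{prop}\label{data}
Let $(\rho_0,u_0)$ be smooth, with $\rho_0$ valued in a fixed compact subset of $(0,\infty)$, and with norm at most $M\ge1$ in $H^{s+1}\times H^s$. There is $C_1=C(M/\e)^{p}$, where $p=p(s,d)$, with the following property. Suppose that every defect of order $l\le s$ has norm at most $\gamma$ in $H^{s-l+1/2}(\p\Omega)$, where $0<\gamma\le C_1^{-2}$. Then there are smooth data, compatible to all orders, within distance $C_1\gamma$ of $(\rho_0,u_0)$ in $H^{s+1}\times H^s$.
\end{prop}

\begin{proof}
Give $\nabla^k\rho_0$ the degree $k$ and $\nabla^ku_0$ the degree $k+1$. By induction, $\rho_j$ and $u_j$ are polynomials in these quantities, of degree at most $2j$ and $2j+1$ respectively, with coefficients smooth in $\rho_0$. A factor of the full degree can only occur alone. Such terms are computed from
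\[
\rho_{j+1}=-\rho_0\dv u_j+\cdots,\qquad u_{j+1}=\e^2K(\rho_0)\nabla\Delta\rho_j+\cdots .
\]
Up to a sign and powers of $\rho_0$ and $\e^2K(\rho_0)$, the leading part of $(\rho_j,u_j)$ is therefore
\[
(\Delta^{j-1}\dv u_0,\ \nabla\Delta^j\rho_0)\ \text{ for odd }j,\qquad
(\Delta^j\rho_0,\ \nabla\Delta^{j-1}\dv u_0)\ \text{ for even }j\ge2 .
\]
Consequently, a condition of order $l$ contains exactly one of the traces $\p_n^l\rho_0$ and $\p_n^{l-1}u_0\cdot n$. It contains it linearly, with a coefficient bounded below in modulus by $c$ times a power of $\e$. When there are two conditions of the same order, they contain different traces. Hence the conditions of order $l$ can be enforced by adding to $\rho_0$ a function that is $O(\delta^l)$, and to $u_0$ a field that is $O(\delta^{l-1})$, with suitable leading coefficients. This does not affect the conditions of lower order.

For $l=0,\dots,s$ in turn, we make this correction with the standard right inverse of the trace operator, which preserves smoothness. The defects of order at most $s$ are locally Lipschitz functions of the data in the stated norms, with constants polynomial in $M$. So these finitely many corrections have total size at most $C_1\gamma/2$.

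For $l>s$, we use corrections $\chi(\lambda_l\delta)\delta^l\varphi_l(y)$ and $\chi(\lambda_l\delta)\delta^{l-1}\psi_l(y)\nu$. Their norm in $H^l\times H^{l-1}$ tends to zero as $\lambda_l\to\infty$, and we make it at most $2^{-l}\gamma$. The series of corrections then converges in every Sobolev space.
\end{proof}

In the rest of this subsection $\e$ is fixed. By changing $K$, $a$ and $b$, we may take $\e=1$. In terms of the momentum $m=\rho u$, and with $\bU=(\rho,\nabla\rho,m)$, consider the linear problem
\begin{equation}\label{frozen}
\left\{
\begin{array}{l}
\p_t\rho+\dv m=0,\\[2pt]
\bar D_tm+\bar u\dv m-\bar\rho\,\mathcal T\rho=G,\\[2pt]
m\cdot n=0,\quad\B\rho=b\quad\text{on }\p\Omega .
\end{array}\right.
\end{equation}
Here $(\bar\rho,\bar m)$ is a given smooth pair with $\inf\bar\rho>0$ and $\bar m\cdot n=0$, and
\[
\bar u=\bar m/\bar\rho,\quad \bar K=K(\bar\rho),\quad \bar D_t=\p_t+\bar u\cdot\nabla,\quad
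\mathcal T\rho=\nabla(\bar K\Delta\rho)+\nabla^2\rho\,\nabla\bar K .
\]
The coefficients of \eqref{frozen} are functions of $\bar\bU=(\bar\rho,\nabla\bar\rho,\bar m)$ only. Problem \eqref{EK}--\eqref{BC} is the case $\bar\bU=\bU$, $G=\mathcal G(\bU)$, where
\[
\mathcal G(\bU)=(u\cdot\nabla\rho)u-\rho g'(\rho)\nabla\rho+\tfrac12\rho K''(\rho)|\nabla\rho|^2\nabla\rho .
\]
We call \eqref{frozen} homogeneous if $b=0$ and, in the half-space, $\rho$ vanishes at infinity.

\begin{prop}\label{linest}
Suppose that $\|\bar\bU\|_{\cH^{s-2}}+\|1/\bar\rho\|_{L^\infty}\le M$ on $[0,T_1]$, with $T_1\le1$. Every smooth solution of \eqref{frozen} satisfies
\begin{equation}\label{high}
\|\bU(t)\|_{\cH^s}\le C(M)\Big(C_b+\|\bU(0)\|_{\cH^s}+\|G(0)\|_{\cH^{s-2}}+\int_0^t\Xi\Big),
\end{equation}
where $C_b$ depends only on the boundary data and
\[
\Xi=\|(\bU,G)\|_{\cH^s}+\|\bar\bU\|_{\cH^s}\|(\bU,G)\|_{\cH^{s-2}} .
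\]
In the homogeneous case $C_b=0$, and moreover
\begin{equation}\label{low}
\|\bU(t)\|\le C(M)\Big(\|\bU(0)\|+\int_0^t\|G\|\Big).
\end{equation}
\end{prop}

\begin{proof}
Denote the right-hand side of \eqref{high} by $\mathcal I$, allowing $C(M)$ to change from line to line.

\emph{Step 1: time derivatives.} In the homogeneous case, put $w=(m-\rho\bar u)/\bar\rho$. Using the first equation, we find
\begin{gather*}
\bar D_tm+\bar u\dv m=\bar\rho\bar D_tw+w\bar D_t\bar\rho+\rho\bar D_t\bar u+(\bar u\cdot\nabla\rho)\bar u,\\
\mathcal T\rho=\nabla\dv(\bar K\nabla\rho)-\nabla^2\bar K\,\nabla\rho .
\end{gather*}
Take for $q$ a constant so large that \eqref{h2} holds. Then $(\rho,w)$ solves \eqref{lin} with coefficients $(\bar\rho,\bar u,q)$ and with
\begin{equation}\label{equiv}
f=0,\qquad F=G/\bar\rho+\mathbb B\bU .
\end{equation}
Here $\mathbb B$ is a smooth function of $\bar\bU$ and its first derivatives in $(t,x)$. By \eqref{sob}, Proposition \ref{energy} applies and gives \eqref{low}.

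For general $b$, the pair $\p_t^{s/2}(\rho,m)$ solves the homogeneous problem. Its source is $\p_t^{s/2}G$ plus terms
\[
\p_t^j\big(c(\bar\bU)\big)\,\p_t^{s/2-j}\nabla^k\bU,\qquad j\ge1,\quad k\le2,
\]
where $c$ stands for various smooth functions. Each factor has weight at most $s$, and the total weight is at most $s+2$. By \eqref{prod} and \eqref{low},
\begin{equation}\label{s1}
\|\p_t^{s/2}\bU(t)\|+\|(\bU,G)(t)\|_{\cH^{s-2}}\le\mathcal I ,
\end{equation}
where the second term is estimated by integration in time.

\emph{Step 2: the curl.} The expression $\curl\mathcal T\rho=\sum_k\nabla\p_k\bar K\wedge\nabla\p_k\rho$ contains no third derivative. Take the curl of the second equation in \eqref{frozen}. In the term $\nabla\dv m\wedge\bar u$, replace $\dv m$ by $-\p_t\rho$. In the term $\nabla\bar\rho\wedge\mathcal T\rho$, express $\mathcal T\rho$ by the second equation. This yields
\[
\bar D_t\curl m=\mathbb C\,\p_t\bU+H,\qquad \mathbb C\bU:=\nabla\rho\wedge\bar u+\nabla\ln\bar\rho\wedge m .
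\]
The matrix $\mathbb C$ is a function of $\bar\bU$. The remainder $H$ consists of $\curl G$ and of terms $c(\bar\bU)G$, $c(\bar\bU)\nabla\bU$ and $c(\bar\bU)\nabla\bar\bU\,\nabla\bU$. Hence $\|H\|_{\cH^{s-1}}\le C(M)\Xi$.

The term $\mathbb C\,\p_t\bU$ has one derivative too many. For $\langle\alpha\rangle\le s-1$, we therefore introduce
\[
\omega_\alpha=\p^\alpha\curl m-\mathbb C\,\p^\alpha\bU,
\]
which satisfies
\begin{align*}
\bar D_t\omega_\alpha={}&\p^\alpha H-[\p^\alpha,\bar u\cdot\nabla]\curl m+[\p^\alpha,\mathbb C]\p_t\bU\\
&-(\bar D_t\mathbb C)\p^\alpha\bU-\mathbb C(\bar u\cdot\nabla)\p^\alpha\bU .
\end{align*}
Now no factor has weight above $s$, and the right-hand side is bounded in $L^2$ by $C(M)\Xi$. Since $\bar u\cdot n=0$, the $L^2$ estimate for this transport equation gives
\begin{equation}\label{s2}
\|\curl m(t)\|_{\cH^{s-1}}\le\mathcal I+C(M)\|\bU(t)\|_{\cH^{s-1}} .
\end{equation}

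\emph{Step 3: space derivatives.} Write \eqref{frozen} as
\[
\dv m=-\p_t\rho,\qquad \nabla\Delta\rho=(\bar\rho\bar K)^{-1}(\p_tm-G)+c(\bar\bU)\nabla\bU .
\]
Let $Y_j=\|\p_t^j\bU\|_{H^{s-2j}}$. For $j<s/2$, apply $\p_t^j$ to these identities. We use \eqref{divcurl} with $k=s-2j-1$ and \eqref{ell} with $k=s-2j-2$, after subtracting a fixed extension of the boundary data when $j=0$. Only derivatives of weight at most $s-2$ fall on $\bar\bU$ and $G$. From \eqref{prod}, \eqref{s1} and \eqref{s2}, we get
\[
Y_j\le C(M)\big(Y_{j+1}+\|\bU\|_{\cH^{s-1}}\big)+\mathcal I,\qquad Y_{s/2}\le\mathcal I .
\]
Descending induction on $j$, followed by \eqref{interp} and \eqref{s1}, proves \eqref{high}.
\end{proof}

We say that a smooth function is flat if all its time derivatives vanish at $t=0$.

\begin{prop}\label{linex}
If $G$ is smooth and flat, the homogeneous problem \eqref{frozen} has a smooth flat solution on $[0,T_1]$.
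\end{prop}

\begin{proof}
Let $L$ have the coefficients $\bar K$ and $q$ of Step 1 above. For smooth flat $F$, we first solve the model problem
\begin{equation}\label{model}
\p_tr+\dv(r\bar u+\bar\rho w)=0,\qquad \bar D_tw+(\nabla\bar u)^Tw+\nabla Lr=F,
\end{equation}
with $w\cdot n=0$ and $\B r=0$. The flow $X(t,\cdot)$ of $\bar u$ is a diffeomorphism of $\overline\Omega$. Put
\[
A=\nabla X,\qquad J=\det A,\qquad \mathbb M=(J\,\bar\rho\circ X)^{-1}A^TA .
\]
We look for the solution in the form
\[
J\,r\circ X=-\dv\xi,\qquad A^T\,w\circ X=\mathbb M\p_t\xi .
\]
The first equation of \eqref{model} then holds by Piola's identity, and the second becomes
\begin{equation}\label{xi}
\p_t(\mathbb M\p_t\xi)+\nabla\big((Lr)\circ X\big)=\hat F:=A^TF\circ X .
\end{equation}

Let $\mathcal W=\{\zeta\in L^2:\dv\zeta\in\mathcal V,\ \zeta\cdot n=0\}$. Define a form on $\mathcal V$ by $\hat Q_t(J\,r\circ X,J\,\psi\circ X)=Q(r,\psi)$. It is symmetric, coercive and smooth in $t$. The weak form of \eqref{xi} is
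\[
\int_\Omega\p_t(\mathbb M\p_t\xi)\cdot\zeta+\hat Q_t(\dv\xi,\dv\zeta)=\int_\Omega\hat F\cdot\zeta,\qquad\zeta\in\mathcal W .
\]
The Galerkin approximations with zero initial data are flat. Differentiate their equation $j$ times and test it with $\p_t^{j+1}\xi$. In the terms where a derivative falls on $\hat Q_t$, integrate by parts once in time. Gronwall's inequality then bounds $\|\p_t^{j+1}\xi\|+\|\p_t^j\xi\|_{\mathcal W}$, by induction on $j$. In the limit we obtain a flat solution $\xi\in C^\infty([0,T_1];\mathcal W)$.

Test fields with compact support give \eqref{xi} in distributions. So $Lr\in H^{-1}$ has its gradient in $L^2$, and therefore $Lr\in H^1$. The traces of $\dv\zeta$, $\zeta\in\mathcal W$, include all test functions on $\p\Omega$ in case (R). The weak form thus yields the natural condition $\B r=0$ in that case.

Suppose now that $\xi\in C^\infty([0,T_1];H^k)$ for some $k\ge0$. By \eqref{xi} and elliptic regularity for $L$, we have $\dv\xi\in C^\infty([0,T_1];H^{k+3})$. Furthermore, $\curl(\mathbb M\p_t\xi)=\int_0^t\curl\hat F$ is smooth, and $\p_t\xi\cdot n=0$. This is the div--curl system for $w$, written in the coordinates $X$. Applying its regularity theory successively to $\p_t\xi,\p_t^2\xi,\dots$, we get $\xi\in C^\infty([0,T_1];H^{k+1})$. Hence the solution of \eqref{model} is smooth.

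By \eqref{equiv}, the model problem is the homogeneous problem \eqref{frozen} with source $\bar\rho F+\mathbb B'\bU$, for a smooth matrix $\mathbb B'(t,x)$. Denote its solution by $\bU=\mathcal S(\bar\rho F)$. From \eqref{high} and Gronwall's inequality,
\[
\|\mathcal SG(t)\|_{\cH^s}\le C_s\int_0^t\|G\|_{\cH^s}
\]
for every admissible $s$. The Neumann series for the equation $\bU=\mathcal S(G-\mathbb B'\bU)$ therefore converges in all these norms. Its sum is the required solution.
\end{proof}

\noindent\textbf{Proof of Theorem \ref{T1}.}
Assume first that the data are smooth and compatible to all orders. The formal time derivatives $m_j$ of the momentum satisfy $m_j\cdot n=0$ and $\B\dv m_j=0$. Take a Borel sum $m^{(0)}=\sum_j\chi(\lambda_jt)t^jm_j/j!$, and set $\rho^{(0)}=\rho_0-\int_0^t\dv m^{(0)}$. This pair satisfies the first and third lines of \eqref{frozen}, and has the Taylor series of the formal solution at $t=0$.

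Define $\bU^{(k+1)}$ as the solution of \eqref{frozen} with $\bar\bU=\bU^{(k)}$ and $G=\mathcal G(\bU^{(k)})$, and with the same Taylor series. It exists by Proposition \ref{linex}, because $\bU^{(k+1)}-\bU^{(0)}$ has to solve a homogeneous problem with a flat source.

Fix $M=2(\|\bU^{(0)}(0)\|_{\cH^s}+\|1/\rho_0\|_{L^\infty})$, which is bounded in terms of $M_0$. Suppose that $\|\bU^{(k)}\|_{\cH^s}\le M_1$ on $[0,T_1]$. If $T_1$ is small in terms of $M$ and $M_1$, integration in time shows that the hypothesis of Proposition \ref{linest} holds with this $M$. Also, $\|\mathcal G(\bar\bU)\|_{\cH^s}\le C(M)(1+\|\bar\bU\|_{\cH^s})$ by \eqref{prod}. Hence
\begin{equation}\label{iter}
\|\bU^{(k+1)}(t)\|_{\cH^s}\le C(M)+C(M,M_1)\int_0^t\big(1+\|\bU^{(k+1)}\|_{\cH^s}\big).
\end{equation}
We choose $M_1=2C(M)+M$, and then $T_1$ small. The bound $M_1$ then holds for $k=0$ and propagates to all $k$.

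The difference of two consecutive iterates solves a homogeneous problem with $|G|\le C|\bU^{(k)}-\bU^{(k-1)}|$. By \eqref{low}, the sequence converges in $C([0,T_1];L^2)$. Next we apply \eqref{high} with $s+2$ in place of $s$. The functions $y_k=\|\bU^{(k)}\|_{\cH^{s+2}}$ satisfy the linear inequality
\[
y_{k+1}(t)\le C+C\int_0^t(y_k+y_{k+1}),
\]
so they are bounded on $[0,T_1]$. Repeating this argument bounds all higher norms, and the limit is a smooth solution.

For a smooth solution, the same estimates with $\bar\bU=\bU$ give $\|\bU\|_{\cH^s}\le M_1$ and a lower bound for $\rho$, up to a time $T_0$ that depends only on $M_0$. On that interval they also bound all higher norms, as long as the solution exists. The solution can thus be restarted, and it extends to $[0,T_0]$.

The proof of \eqref{low} applies to the difference of any two solutions in the class of the theorem. This gives uniqueness and the Lipschitz bound. Finally, let the data be in $H^{s+1}\times H^s$ and compatible up to order $s$. We approximate them by smooth data, which we correct by Proposition \ref{data}. The corresponding solutions are bounded in $L^\infty(0,T_0;\cH^s)$ and converge in $C([0,T_0];H^1\times L^2)$. By interpolation, their limit is the desired solution. \qed

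\subsection{Coercivity and the construction of approximate solutions}
We return to small $\e$ and assume (H). For fixed $(t,y)$, a prime on $\Phi$ denotes $\p_\theta$. From $\Pi=\frac12K\Phi^2$ and \eqref{profile}, we have
\begin{equation}\label{second}
\p_z^2\Theta=\Phi\Phi',\qquad K(\Theta)\p_z^2\Theta+\tfrac12K'(\Theta)(\p_z\Theta)^2=g(\Theta)-g(\varrho).
\end{equation}
On the half-line $z>0$, let
\begin{gather*}
L_0=-\p_z\big(K(\Theta)\p_z\big)+q_0,\qquad q_0=g'(\Theta)-K'(\Theta)\p_z^2\Theta-\tfrac12K''(\Theta)(\p_z\Theta)^2,\\
Q_0(r)=\int_0^\infty\big(K(\Theta)|\p_zr|^2+q_0r^2\big)dz+aK(\rho_w)r(0)^2 .
\end{gather*}
In case (D) we consider only functions with $r(0)=0$.

\begin{prop}\label{coer1}
We have $Q_0(r)\ge c\|r\|^2_{H^1(0,\infty)}$, uniformly in $(t,y)$.
\end{prop}

\begin{proof}
Differentiating $\Pi=\frac12K\Phi^2$ twice in $\theta$ gives
\[
g'=\tfrac12K''\Phi^2+2K'\Phi\Phi'+K(\Phi')^2+K\Phi\Phi'' .
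\]
With $\beta(z)=\Phi'(\Theta,\varrho)$, it follows that $q_0=K\beta^2-\p_z(K\beta)$. An integration by parts yields
\[
Q_0(r)=\int_0^\infty K(\Theta)(\p_zr+\beta r)^2dz+K(\rho_w)\big(\beta(0)+a\big)r(0)^2 .
\]
By \eqref{sign}, this controls $\|\p_zr+\beta r\|^2_{L^2}+r(0)^2$. The function $\beta$ is bounded, and it tends to $\sqrt{g'(\varrho)/K(\varrho)}\ge c$ as $z\to\infty$, uniformly in $(t,y)$. Hence $\exp(-\int_{z'}^z\beta)\le Ce^{-c(z-z')}$ for $z\ge z'\ge0$. Duhamel's formula and Young's inequality bound $\|r\|_{L^2}$, and the bound for $\|\p_zr\|_{L^2}$ follows.
\end{proof}

Let $\B_0r=r(0)$ in case (D), and $\B_0r=-\p_zr(0)+ar(0)$ in case (R). By the Lax--Milgram theorem, the problem $L_0r=h$, $\B_0r=h_0$ is uniquely solvable. If $h$ is rapidly decaying, so is $r$, because the coefficients converge exponentially and $q_0\to g'(\varrho)>0$. Differentiating the problem in $(t,y)$ gives the same conclusion for all derivatives.

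\medskip
\noindent\textbf{Proof of Proposition \ref{app}.}
For $f$ as in \eqref{classA}, we call $f^o(t,x,0)$ the outer symbol of $f$, and $f^b(t,y,z,0)$, $y\in\p\Omega$, its layer symbol. The class $\A$ is stable under products, smooth compositions, $\p_t$ and $\e\nabla$. Its elements are bounded in $L^2\cap L^\infty$. We use three further facts.
\begin{enumerate}
\item[(a)] If both symbols of $f$ vanish, then $f\in\e\A$. This follows from Taylor's formula in $\e$ and $\delta$, since $\delta=\e z$.
\item[(b)] If the layer symbol of $f$ vanishes, then $\nabla f\in\A$. Apply (a) to $\e\nabla f$.
\item[(c)] If $u\in\A$ has zero layer symbol and $u\cdot n=0$, then $u\cdot\nabla$ preserves $\A$. Apply (a) to $\e u\cdot\nabla f$.
\end{enumerate}
Below, a function of $(t,y,z)$ is always evaluated at $z=\delta/\e$ and multiplied by $\chi$.

We treat $\mu$ as a third unknown. We consider $\rho,u,\mu\in\A$ such that $u$ and $\mu$ have zero layer symbol and \eqref{BC} holds. By (b) and (c), the residuals
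\[
\cR_1=\p_t\rho+\dv(\rho u),\qquad\cR_2=\p_tu+u\cdot\nabla u+\nabla\mu,\qquad\cR_3=\mu_\e(\rho)-\mu
\]
belong to $\A$. We start from
\[
\rho=\rho^0+\Upsilon^0,\qquad u=u^0,\qquad\mu=g(\rho^0).
\]
In case (R) we add $\e ze^{-z}\p_n\rho^0(t,y)$ to $\rho$, so that \eqref{BC} holds exactly. Then $\cR_2=0$, and $\cR_3\in\e\A$ by \eqref{second}. The outer symbol of $\cR_1$ vanishes. Step 4 below, with $k=0$, places all three residuals in $\e\A$.

Suppose that $\cR_i\in\e^k\A$ for some $k\ge1$. We remove the symbols of $\e^{-k}\cR_i$ one after another, and denote their current values by $S_i^o$ and $S_i^b$. Terms quadratic in a correction belong to $\e^{k+1}\A$.

\emph{Step 1: the outer symbols.} We solve the linearized Euler system
\begin{gather*}
\p_t\tilde\rho+\dv(\tilde\rho u^0+\rho^0\tilde u)=-S_1^o,\qquad
\p_t\tilde u+u^0\cdot\nabla\tilde u+\tilde u\cdot\nabla u^0+\nabla\tilde\mu=-S_2^o,\\
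\tilde\mu=g'(\rho^0)\tilde\rho+S_3^o,\qquad\tilde u\cdot n|_{\p\Omega}=0 .
\end{gather*}
It is symmetrizable hyperbolic with smooth coefficients, its boundary matrix has constant rank on $\p\Omega$, and the boundary condition is maximal nonnegative. Such a problem has a smooth solution for every smooth source that vanishes near the initial time \cite{Gu90,Sec}. We apply this result after extending the coefficients and sources slightly to $t<0$, keeping $u^0\cdot n=0$, and cutting off the sources there. We then add $\e^k(\tilde\rho,\tilde u,\tilde\mu)$ to $(\rho,u,\mu)$. By (b) and (c), the residuals remain in $\e^k\A$, and now $S_i^o=0$. The next steps do not change the outer symbols.

\emph{Step 2: the density layer.} We add $\e^k\Upsilon$ to $\rho$, where
\[
L_0\Upsilon=-S_3^b,\qquad\B_0\Upsilon=-\B\tilde\rho .
\]
In case (R), $\Upsilon$ is affine in $\e$. This restores \eqref{BC} and gives $S_3^b=0$.

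\emph{Step 3: the momentum equation.} The limit
\[
v(t,y,z)=\lim_{\e\to0}\e^{-1}(u\cdot\nu)(t,y+\e z\nu)
\]
exists by (b). It vanishes at $z=0$, and $\p_zv$ is bounded with all its derivatives. We add $\e^kU_\tau$ to $u$, where the tangential field $U_\tau(t,y,z)$ solves
\[
\big((\p_t+u^0\cdot\nabla_y+v\p_z)U_\tau+U_\tau\cdot\nabla u^0+S_2^b\big)_{\rm tan}=0,\qquad U_\tau|_{t=0}=0 .
\]
This equation is integrated along characteristics. Since $|v|\le Cz$, the characteristic flow changes $z$ by bounded factors, and its derivatives grow at most polynomially in $z$. So $U_\tau$ is smooth and rapidly decaying. The new $S_2^b$ is normal, and we remove it by adding $\e^{k+1}\int_z^\infty S_2^b\cdot\nu\,dz'$ to $\mu$. This changes $\cR_3$ only by an element of $\e^{k+1}\A$. The residual $\cR_1$ stays in $\e^k\A$, because $U_\tau\cdot\nabla\delta=0$.

\emph{Step 4: the continuity equation.} We add $\e^{k+1}U_\nu\nu$ to $u$, where
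\[
U_\nu=-\frac1\Theta\int_0^zS_1^b\,dz' .
\]
This field belongs to $\e^{k+1}\A$ and vanishes on $\p\Omega$. It changes $S_1^b$ by $\p_z(\Theta U_\nu)=-S_1^b$, and it changes $\cR_2$ by an element of $\e^{k+1}\A$.

By (a), all the residuals now belong to $\e^{k+1}\A$. We stop when they belong to $\e^{N+1}\A$, so that $\cR_2+\nabla\cR_3\in\e^N\A$. Finally, we add to $u$ the field $-\chi\delta\,(\cR_1/\rho)|_{\p\Omega}\,\nu$. It keeps the orders of the residuals and makes $\cR_1$ vanish on the boundary. Properties (i)--(iii) follow from the construction. \qed

\begin{prop}\label{coer2}
For small $\e$, the form $Q$ with coefficients $\rho_a$ and $q[\rho_a]$ satisfies $Q(r,r)\ge c\|r\|^2_{H^1_\e}$ on $\mathcal V$, uniformly on $[0,T]$.
\end{prop}

\begin{proof}
Take smooth functions of $\delta$ with $\chi_1^2+\chi_2^2=1$, where $\chi_1=1$ for $\delta\le\kappa$ and $\chi_1=0$ for $\delta\ge2\kappa$. Then
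\[
Q(r,r)\ge Q(\chi_1r,\chi_1r)+Q(\chi_2r,\chi_2r)-C_\kappa\e^2\|r\|^2 .
\]
On the support of $\chi_2$, the function $q[\rho_a]$ converges uniformly to $g'(\rho^0)\ge c$. On the support of $\chi_1$ we use normal coordinates. There $K(\rho_a)$, $q[\rho_a]$ and the Jacobian differ by $O(\kappa+\e)$ from $K(\Theta)$, $q_0$ and $1$. We apply Proposition \ref{coer1} on each normal line and keep the tangential part of the gradient. This gives
\[
Q(\chi_1r,\chi_1r)\ge\big(c-C(\kappa+\e)\big)\|\chi_1r\|^2_{H^1_\e}.
\]
It remains to fix $\kappa$ small and then take $\e$ small.
\end{proof}

\begin{rmk}\label{sharp}
Linear stability can fail without the inequality in \eqref{sign}. Let $\Omega$ be bounded, and let $(\rho^0,u^0)=(\varrho,0)$ be constant. Take a constant $a<-\sqrt{g'(\varrho)/K(\varrho)}$ and $b=a\varrho$. The rest of (H) holds with $\rho_w=\varrho$, but $Q_0(e^{az})<0$. Localizing $e^{az}$ gives a function $r$ of mean zero, supported in a ball of radius $O(\e)$, with
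\[
Q(r,r)\le-c\|r\|^2\le-c'\e^{-2}\|\nabla\Delta_{\rm N}^{-1}r\|^2,
\]
where $\Delta_{\rm N}$ is the Neumann Laplacian. A minimizer of $Q(r,r)/\|\nabla\Delta_{\rm N}^{-1}r\|^2$ among functions of mean zero satisfies $\varrho\Delta Lr=\lambda^2r$ and $\p_nLr=\B r=0$, with $\lambda\ge c/\e$. Then $e^{\lambda t}(r,-\lambda^{-1}\nabla Lr)$ solves \eqref{lin} with $f=0$ and $F=0$.
\end{rmk}

\subsection{A priori assumption, time derivatives and vorticity}
Let $(\rho^\e,u^\e)$ be a smooth solution of \eqref{EK}--\eqref{BC} on $[0,T']$, with $T'\le T$. We make the a priori assumption
\begin{equation}\label{apriori}
\Lambda(t):=\|\bV(t)\|_{\cH^s}\le\e^{1+d/2},\qquad0\le t\le T'.
\end{equation}
By \eqref{sob}, it implies
\begin{equation}\label{small}
|\p^\alpha\bV|\le C\e\qquad\text{for }\langle\alpha\rangle\le4 .
\end{equation}
Proposition \ref{app} and facts (b), (c) give, for every $\alpha$,
\begin{equation}\label{slow}
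\begin{gathered}
|\p^\alpha(\rho_a,u_a)|+|(\p_t+u_a\cdot\nabla)\p^\alpha\rho_a|\le C_\alpha,\\
|\p^\alpha(Z\rho_a,Zu_a,\e\nabla u_a)|\le C_\alpha\e .
\end{gathered}
\end{equation}

We call a term admissible if it has the form
\[
\e^{-1}h\prod_{i=1}^p\p^{\alpha_i}\bV,\qquad\langle\alpha_i\rangle\le s,\quad\sum_i\langle\alpha_i\rangle\le s+2,
\]
where either $p\ge2$ and $|h|\le C$, or $p=1$ and $|h|\le C\e$. By \eqref{prod} and \eqref{apriori}, an admissible term is bounded in $L^2$ by $C\Lambda$.

\begin{prop}\label{time}
Under \eqref{apriori}, for small $\e$ and $t\le T'$,
\begin{equation}\label{Et}
\mathcal E(t):=\sum_{j\le s/2}\|Z^j\bV(t)\|+\|\e\curl w(t)\|_{\cH^{s-1}}\le C\Big(\Lambda(0)+\e^N+\int_0^t\Lambda\Big).
\end{equation}
\end{prop}

\begin{proof}
We first check that Proposition \ref{energy} applies to the coefficients $(\rho^\e,u^\e,q[\rho^\e])$, with $M$ independent of $\e$. By \eqref{small}, $K(\rho^\e)$ and $q[\rho^\e]$ differ from $K(\rho_a)$ and $q[\rho_a]$ by $O(\e)$. So \eqref{h2} follows from Proposition \ref{coer2}. Let $D_t=\p_t+u^\e\cdot\nabla$. For a space derivative $\p^\alpha$ of order at most two,
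\[
D_t\p^\alpha\rho^\e=(\p_t+u_a\cdot\nabla)\p^\alpha\rho_a+w\cdot\nabla\p^\alpha\rho_a+D_t\p^\alpha r
\]
is bounded, by \eqref{small} and \eqref{slow}. Thus $D_t\rho^\e$ and $D_tq[\rho^\e]$ are bounded. The other bounds in \eqref{h1} follow directly from \eqref{small} and \eqref{slow}.

Write \eqref{EK} as $\p_tU+\mathcal N(U)=0$, with $U=(\rho,u)$, and let $V=U^\e-U_a$. The expression $\e\mathcal N(U)$ is a polynomial in $u$, $\e\nabla u$ and $(\e\nabla)^k\rho$, $1\le k\le3$. Its coefficients are smooth in $\rho$ and independent of $\e$. For $j\le s/2$, the pair $Z^jV$ satisfies the homogeneous boundary conditions and
\[
\big(\p_t+\mathcal N'(U^\e)\big)Z^jV=(f_j,F_j)-\e^NZ^j(R_\rho,R_u).
\]
For $j=0$, the source $(f_0,F_0)=\mathcal N'(U^\e)V-\mathcal N(U^\e)+\mathcal N(U_a)$ is quadratic in $V$. For $j\ge1$, write
\[
Z^j\mathcal N(U)=\mathcal N'(U)Z^jU+\mathcal C_j(U).
\]
Every monomial of $\mathcal C_j$ has at least two factors that carry time derivatives, and none carries more than $j-1$ of them. We have
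\[
(f_j,F_j)=-\big(\mathcal N'(U^\e)-\mathcal N'(U_a)\big)Z^jU_a-\big(\mathcal C_j(U^\e)-\mathcal C_j(U_a)\big).
\]

Substitute $U^\e=U_a+V$ and apply Taylor's formula to the coefficients. Each resulting term contains a factor coming from $V$. It contains in addition either a second such factor or a derivative of $ZU_a$, which is $O(\e)$ by \eqref{slow}. In $f_j$, $\e\nabla f_j$ and $F_j$, the factors $\bV$ carry at most two space derivatives in all. For $j\ge1$, each of them carries at most $j-1$ time derivatives. So each has weight at most $2j\le s$, and the total weight is at most $s+2$. All the terms are therefore admissible, also for $j=0$, and
\[
\|f_j\|_{H^1_\e}+\|F_j\|\le C\Lambda .
\]

In case (D) we must also check that the source of the first equation vanishes on $\p\Omega$. This holds for $Z^jR_\rho$ by Proposition \ref{app}. The function $f_j$ is a sum of terms $\dv(\varphi v)$, where $v$ is tangent to $\p\Omega$ and $\varphi$ is either $Z^ir$, or $Z^i\rho_a$ with $i\ge1$. Such a $\varphi$ vanishes on $\p\Omega$, and hence so does $\dv(\varphi v)$. Proposition \ref{energy} now bounds the first term of $\mathcal E$.

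For the second term, take the curl of the difference of the momentum equations. The function $\omega=\e\curl w$ satisfies
\[
D_t\omega=-\sum_k\nabla u^\e_k\wedge\e\p_kw-\e\curl(w\cdot\nabla u_a)-\e^{N+1}\curl R_u .
\]
Apply $\p^\alpha$ with $\langle\alpha\rangle\le s-1$. On the right-hand side, and in the commutator $[\p^\alpha,u^\e\cdot\nabla]\omega$, the field $u_a$ is always differentiated. By \eqref{slow}, all these terms are admissible, except the remainder, which is $O(\e^N)$ in $L^2$. Since $u^\e\cdot n=0$ and $\dv u^\e$ is bounded, the $L^2$ estimate for the transport equation completes the proof of \eqref{Et}.
\end{proof}

\subsection{Estimates of the space derivatives}

\begin{prop}\label{space}
Under \eqref{apriori}, for small $\e$, we have $\Lambda\le C(\mathcal E+\e^N)$ on $[0,T']$.
\end{prop}

\begin{proof}
The equations for the error, multiplied by $\e$, take the form
\begin{equation}\label{static}
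\e\dv w=-\frac{Zr}{\rho^\e}+h_1,\qquad\e^3\nabla\Delta r=\frac{Zw}{K(\rho^\e)}+h_2 .
\end{equation}
Here
\[
\rho^\e h_1=-u^\e\cdot\e\nabla r-w\cdot\e\nabla\rho_a-\e r\dv u_a-\e^{N+1}R_\rho .
\]
Apart from the term containing $\e^{N+1}R_u$, the function $h_2$ involves the error only through $\bV$ and $\e\nabla\bV$, and vanishes with them. By \eqref{prod} and \eqref{slow},
\[
\|h_1\|_{\cH^{s-1}}+\|h_2\|_{\cH^{s-2}}\le C\big(\|\bV\|_{\cH^{s-1}}+\e^N\big).
\]

Put $Y_j=\|Z^j\bV\|_{H_\e^{s-2j}}$. For $j<s/2$, apply $Z^j$ to \eqref{static}, and use \eqref{divcurl} with $k=s-2j-1$ and \eqref{ell} with $k=s-2j-2$. The terms in which all derivatives fall on $Zr$ or $Zw$ are bounded by $CY_{j+1}$. In the other terms, each factor is either a pure time derivative, controlled by $\mathcal E$, or a derivative of $\bV$ of weight at most $s-1$. Therefore
\[
Y_j\le C\big(Y_{j+1}+\mathcal E+\|\bV\|_{\cH^{s-1}}+\e^N\big),\qquad Y_{s/2}\le\mathcal E .
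\]
Descending induction on $j$ and \eqref{interp} give the result.
\end{proof}

\noindent\textbf{Proof of Theorem \ref{T2}.}
By Proposition \ref{data} and the approximation argument used for Theorem \ref{T1}, it suffices to consider smooth data that are compatible to all orders.

The identities \eqref{static} express $Z^{j+1}\bV$ through derivatives containing at most $j$ factors $Z$. By induction on $j$ and \eqref{prod}, the assumption on the data gives
\[
\Lambda(0)\le C\big(\|\bV(0)\|_{H^s_\e}+\e^N\big).
\]
As long as \eqref{apriori} holds, Propositions \ref{time} and \ref{space} and Gronwall's inequality yield
\[
\Lambda(t)\le C_*\big(\|\bV(0)\|_{H^s_\e}+\e^N\big),
\]
where $C_*$ does not depend on $\e$, $T'$ or $c_0\le1$. Since $N>1+d/2$, the right-hand side is at most $\frac12\e^{1+d/2}$ if $c_0$ and $\e_0$ are small. Thus \eqref{apriori} persists on the part of $[0,T]$ where the solution exists. For fixed $\e$, it bounds the solution in $H^{s+1}\times H^s$ and keeps $\rho^\e$ away from zero. By Theorem \ref{T1}, the solution extends to $[0,T]$, and \eqref{main} follows.

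It remains to exhibit compatible data. Take the initial value of the approximate solution of order $N'>N$. Its norm in $H^{s+1}\times H^s$ is $O(\e^{-s-1})$. The approximate solution satisfies \eqref{BC} exactly, and \eqref{EK} up to an element of $\e^{N'}\A$. Hence the defects of order at most $s$ are $O(\e^{N'-p_1})$, with $p_1$ depending only on $s$ and $d$. Proposition \ref{data} provides smooth data, compatible to all orders, at distance $O(\e^{N'-p_2})$, again with $p_2=p_2(s,d)$. We choose $N'\ge N+p_2$. By Proposition \ref{app}(iii), these data satisfy $\|\bV(0)\|_{H^s_\e}\le C\e^N$. \qed

\end{document}
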